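\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\title{All-forms-isospectral hyperbolic manifolds need not be representation-equivalent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Af}{\mathbf{A}_f}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Tw}{\mathcal{Z}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Or}{\mathrm{O}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\Isom}{\mathrm{Isom}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\sn}{\mathrm{sn}}
\newcommand{\sw}{\mathrm{sw}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\goesinto}{\backslash}
\newcommand{\proofend}{$\quad \qed$\par\medskip}

\begin{document}
\maketitle

\begin{abstract}
Let $d\ge3$. We construct two closed connected hyperbolic $d$-manifolds
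that have the same spectrum on $p$-forms for every $p$, and the same
number of closed geodesics of every length, but different spectra on
symmetric $2$-tensors. So they are not representation-equivalent, and a
conjecture of Doyle and Rossetti fails, even for manifolds, in every
dimension above $2$. For large $d$ there are inequivalent pairs that are
isospectral on all forms and on all tensors of rank up to $d/14$.
We also construct connected flat manifolds that are isospectral on all
forms and are not representation-equivalent.
\end{abstract}

\section{Statement}

Our manifolds will be closed, connected and orientable.
A \emph{natural bundle} on a Riemannian $d$-manifold is one associated to
a finite-dimensional representation of $\Or(d)$, and its \emph{spectrum}
is the spectrum of $\nabla^*\nabla$. For $p$-forms in constant curvature
this operator differs from the Hodge Laplacian by a known constant.
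Two manifolds are \emph{all-forms-isospectral} if they have the same
spectrum on $p$-forms for every $p$.

Hyperbolic manifolds $\Gamma_1\goesinto H^d$ and $\Gamma_2\goesinto H^d$
are \emph{representation-equivalent} if the representations
$L^2(\Gamma_i\goesinto\Isom(H^d))$ are equivalent, and likewise for flat
manifolds. Such manifolds are isospectral on every natural bundle.
Doyle and Rossetti \cite{dr} proved that for $d=2$ the spectrum on
functions determines the representation. They conjectured that in any
dimension the spectra on forms would determine it. We will prove:

\begin{theorem}\label{th:main}
For every $d\ge3$ there is an arithmetic hyperbolic $d$-manifold with two
connected double covers $M_1,M_2$ such that
\begin{enumerate}
\item $M_1$ and $M_2$ are all-forms-isospectral;
\item they have the same number of primitive closed geodesics of each length;
\item they have different spectra on symmetric $2$-tensors.
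\end{enumerate}
In particular they are not representation-equivalent, and their complex
length spectra differ.
\end{theorem}

It would be natural to try to repair the conjecture by adding symmetric
$2$-tensors to the list of bundles. But no fixed finite list of tensor
bundles will do.

\begin{theorem}\label{th:many}
Suppose a nonzero representation $\rho$ of $\Or(d)$ contains fewer than
$2^{\lfloor\sqrt d\rfloor-2}/d$ distinct irreducible representations of
$\Or(d-1)$. Then there are two hyperbolic $d$-manifolds that are
isospectral on the bundle of every subrepresentation of $\rho$ and are
not representation-equivalent.

In particular, for all large $d$ there is such a pair that is isospectral
on all forms and on all tensor bundles of rank at most $d/14$.
\end{theorem}

Doyle and Rossetti also asked for connected flat examples, preferably
manifolds. These are much easier to come by.

\begin{theorem}\label{th:flat}
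For every $d\ge218$ there are two flat $d$-manifolds that are
all-forms-isospectral but have different spectra on symmetric $2$-tensors.
\end{theorem}

\section{Examples}\label{sec:ex}

We first show how geodesics can be traded against one another without
disturbing the spectrum on forms.

Put $n=\lfloor(d-1)/2\rfloor$. A closed geodesic has a length $\ell$, and
its holonomy has rotation angles $\theta_1,\dots,\theta_n$.
Its \emph{type} is the pair $(x,P)$, where
\[
x=2\cosh\ell,\qquad P(Y)=\prod_{j=1}^n(Y-2\cos\theta_j).
\]
Let $W_M(x,P)$ be the number of oriented closed geodesics of this type on
$M$, each weighted by the length of the underlying primitive geodesic.
A geodesic enters the trace formula for forms through a linear function
of the coefficients of $P$, divided by $P(x)$.

Let $k=\Q(\sqrt3)$ and $\OO=\Z[\sqrt3]$, and let a prime denote the
conjugation $\sqrt3\mapsto-\sqrt3$.
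For $n=1$, attach weights $b$ to five polynomials $P=Y-y$:
\[
\begin{array}{c|ccccc}
\theta&30^\circ&60^\circ&90^\circ&120^\circ&150^\circ\\
y&\sqrt3&1&0&-1&-\sqrt3\\ \hline
b&1&3&-8&3&1
\end{array}
\]
For $n=2$, attach weights to ten polynomials, listed by their roots, with
all signs chosen independently:
\[
\begin{array}{c|ccccc}
\mbox{roots}&0,\pm1&0,\pm\sqrt3&1,-1&\sqrt3,-\sqrt3&\pm1,\pm\sqrt3\\ \hline
b&1&-1&-6&2&1
\end{array}
\]
In both cases
\begin{equation}\label{eq:rel}
\sum_P b(P)\,P(Y_1)\,P'(Y_2)=0.
\end{equation}
Indeed, the terms of odd degree in the roots cancel by symmetry. For
$n=1$ this leaves $2+6-8=0$ and $-6+6=0$. For $P=Y^2-sY+q$, the weighted
sums of $1,ss',q,qq'$ are $2-2-6+2+4$, $\ 2+6-8$, $\ 6-6$ and
$-6+18-12$. Writing $s(P)$ for the sum of the roots, we find in the same
way that
\begin{equation}\label{eq:notrel}
\sum_P b(P)\,s(P)^2\,P'(Y)=
\begin{cases}12\,Y,&n=1,\\ 12\,(Y^2-2),&n=2.\end{cases}
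\end{equation}

Now suppose that for each $x$ the discrepancy $W_{M_1}-W_{M_2}$ were
proportional to $b(P)P(x)P'(x')$. The factor $P(x)$ would cancel the
denominator in the trace formula. By \eqref{eq:rel} the forms would
notice nothing, while by \eqref{eq:notrel} the symmetric $2$-tensors would.
Most of our work goes into showing that such trades do occur.

Let $B=B_1\times\dots\times B_r$ be a $k$-algebra of dimension $2n$, where
each $B_j$ is obtained from $k$ by adjoining a root of unity other than
$\pm1$, and $B_1=k(\sqrt{-1})$. A \emph{twist} is an element $z\in B$ of
finite order with $k[z]=B$. Its characteristic polynomial $Q_z$ has
distinct roots, none equal to $\pm1$, and we write
$Q_z(X)=X^nP_z(X+X^{-1})$.

\begin{prop}\label{prop:trade}
Let $d\ge3$. Let $\Tw$ be a nonempty set of twists in $B$ that all have the
same twelfth power, and let $b_z$, $z\in\Tw$, be nonzero integers.
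Then there are connected double covers $M_1,M_2$ of an arithmetic
hyperbolic $d$-manifold, a common multiple $N$ of $12$ and the orders of
the twists, and real numbers $A_t(x)$, such that
\begin{equation}\label{eq:trade}
W_{M_1}(x,P)-W_{M_2}(x,P)=
P(x)P'(x')\sum_{t\in(\Z/N)^\times}A_t(x)
\sum_{z\in\Tw:\;P_{z^t}=P}b_z
\end{equation}
whenever $x\in\OO$, $x>2>|x'|$ and $P\in k[Y]$.
For all other types the left side is zero.
For some such $x=x_0$ we have $A_1(x_0)=A_{-1}(x_0)\ne0$, and
$A_t(x_0)=0$ for $t\ne\pm1$.
\end{prop}

\section{Background}

For orientable hyperbolic surfaces, Huber \cite{huber} showed that the
Laplace spectrum and the length spectrum determine each other. Doyle and
Rossetti \cite{dr} extended this to all compact hyperbolic $2$-orbifolds.
In any dimension, Pesce \cite{pesce} showed that hyperbolic manifolds that
are isospectral on all natural bundles are representation-equivalent. How
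many of these spectra are needed has been asked repeatedly; see the survey
of Lauret and Linowitz \cite{ll}. On the side of geodesics, Kelmer
\cite{kelmer} showed that the lengths, with their multiplicities,
determine the Laplace spectrum. By Theorem \ref{th:main} they do not
determine the holonomies.

In positive curvature, Lauret, Miatello and Rossetti \cite{lmr} found
lens spaces that are all-forms-isospectral and not
representation-equivalent. In curvature zero, \cite{dr} gives a pair of
disconnected $2$-orbifolds.

The closest result to ours is due to Bartel and Page \cite[Theorem A]{bp}.
By refining the method of Vign\'eras \cite{vigneras} and computing with
Hecke characters, they found two hyperbolic $3$-orbifolds of volume
$0.251\ldots$ that are all-forms-isospectral and not
representation-equivalent. So the first hyperbolic counterexample to the
conjecture is theirs. Their orbifolds have different isotropy groups, and
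isospectrality need not survive passage to torsion-free covers. As far as
we know, the question has stayed open for manifolds in every dimension
$d\ge3$, and for orbifolds in every dimension $d\ge4$.

The phenomenon behind both their examples and ours is endoscopy: elements
of an arithmetic group can share their eigenvalues without being
rationally conjugate. It was analyzed for $\mathrm{SL}(2)$ by Labesse and
Langlands \cite{lablan}, and Rajan \cite{rajan} brought it to bear on
isospectrality. Lemma \ref{lem:count} below is a hands-on case of the
pre-stabilization of Langlands and Kottwitz \cite{kottwitz}.
Lemma \ref{lem:ordinary} is an elementary case of the fundamental lemma,
going back to \cite{lablan}, and we took its shape from Waldspurger's
formulas for transfer factors \cite{waldspurger}. We prove both, and use
no theory of automorphic forms. The cancellation in Lemma \ref{lem:select}
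is of the kind found in Sunada's method \cite{sunada}. The new part is a
way to design torsion-free congruence groups for which a prescribed set of
endoscopic terms survives, with prescribed coefficients, and nothing else does.

\section{What we need from Selberg}

For a representation $\sigma$ of $\Or(d-1)$, let $\chi_\sigma(P)$ be its
character at a rotation with polynomial $P$. This is a polynomial with
integer coefficients in the coefficients of $P$. If $\sigma$ is an exterior
power of the standard representation it is linear in them, since it is a
coefficient of the characteristic polynomial of the rotation, up to sign.

We quote two standard facts. The first is the Selberg trace formula for
the heat kernel on a bundle \cite{wallach,miatello}.

\begin{prop}\label{prop:heat}
Let $\rho$ be an irreducible representation of $\Or(d)$. On the associated
bundle over a hyperbolic $d$-manifold $M$, the trace of
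$e^{-\tau\nabla^*\nabla}$ is
\[
\Vol(M)\,h_\rho(\tau)+
\sum_\sigma[\rho:\sigma]\frac{e^{-c(\rho,\sigma)\tau}}{\sqrt{4\pi\tau}}
\sum_{x}\frac{e^{-\ell^2/4\tau}}{(x-2)^{(d-1-2n)/2}}
\sum_P W_M(x,P)\frac{\chi_\sigma(P)}{P(x)} .
\]
Here $\sigma$ runs over the irreducible representations of $\Or(d-1)$,
$[\rho:\sigma]$ is the multiplicity of $\sigma$ in $\rho$, and $h_\rho$
and the constants $c(\rho,\sigma)$ do not depend on $M$.
\end{prop}

The second holds because $W_M(x,P)$ is, up to normalization, a value of
the character of $L^2(\Gamma\goesinto\Isom(H^d))$.
See \cite[Section 7]{dr} and \cite[Section 2]{lmrsurvey}.

\begin{prop}\label{prop:char}
Representation-equivalent hyperbolic manifolds have the same function $W$.
\end{prop}

\section{What we need from arithmetic}\label{sec:arith}

We use the classical theory of quadratic forms, as in O'Meara \cite{omeara}.

Let $V$ be a quadratic space over $k$ of dimension $d+1$, with Gram
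determinant $\Delta$ in a fixed basis. Suppose it has signature $(d,1)$ at
the given real place and is positive definite at the other. Let
$G=\SO(V)$, and let $G^+$ consist of the elements of $G(k)$ that preserve
each sheet of the hyperboloid.

Let $S$ be a finite set of finite places containing those over $2$ and $3$.
Suppose $V$ has a lattice $L$ such that for finite $w\notin S$
\[
L_w\cong\langle1,\dots,1,\Delta_w\rangle,
\]
with $\Delta_w$ of valuation $0$ or $1$. Put $K_w=\SO(L_w)$. Let
$K=K_S\times\prod_{w\notin S}K_w$ be a compact open subgroup of $G(\Af)$
for which $\Gamma=G^+\cap K$ is torsion-free. Then
$M=\Gamma\goesinto H^d$ is an arithmetic hyperbolic manifold, closed
because $V$ is anisotropic.

The \emph{polynomial} of an element of $G$ will mean its characteristic
polynomial, with one factor $X-1$ removed if $d$ is even. A hyperbolic
element of type $(x,P)$ has polynomial
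\[
Q(X)=(X^2-xX+1)\,X^nP(X+X^{-1}).
\]
Only $Q\in\OO[X]$ will concern us. The next observation is familiar from
the theory of Salem numbers.

\begin{lemma}\label{lem:salem}
Let $Q\in\OO[X]$ be the polynomial of a hyperbolic element of $G^+$.
Then $e^\ell$ and $e^{-\ell}$ are roots of the same $k$-irreducible factor
$Q_0$. The roots of the other factors are roots of unity, and the roots
of each factor are closed under inversion.
\end{lemma}

{\bf Proof.}
All roots of $QQ'$ other than $e^{\pm\ell}$ have modulus $1$. The constant
term of a monic factor of $Q$ is a unit, so has norm $\pm1$. Hence a factor
has both of $e^{\pm\ell}$ as roots or neither. In the second case
Kronecker's theorem applies. The last assertion holds because the factors
are real.
\proofend

\subsection*{Counting geodesics adelically}

Write $\sn$ for the spinor norm. By strong approximation, the closure of
$G^+$ in $G(\Af)$ contains $\ker\sn$. Also $\sn(G^+)$ contains all totally
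positive elements of $k$ \cite[104:4, 101:8]{omeara}. So $G^\flat=G^+K$ is
a normal subgroup of finite index in $G(\Af)$ containing $\ker\sn$.

For a locally constant function $f$ of compact support on $G(\Af)$, put
\[
W_Q(f)=\frac1{\Vol(K)}\sum_{\gamma}\
\int_{Z_\gamma\goesinto(Z_{\gamma,\infty}\times G^\flat)}f(g^{-1}\gamma g).
\]
Here $\gamma$ runs over the conjugacy classes of $G^+$ with polynomial $Q$,
and $g$ is the variable in $G^\flat$. The groups $Z_\gamma$ and
$Z_{\gamma,\infty}$ are the centralizers in $G^+$ and $\SO^+(d,1)$. The
latter is the product of $\R$ and a compact group, and we give it length
times probability measure.

If $f$ is a class function on $K$, extended by zero, then splitting
$G^\flat$ into the double cosets $Z_\gamma\delta K$,
$\delta\in Z_\gamma\goesinto G^+/\Gamma$, gives
\begin{equation}\label{eq:unfold}
W_Q(f)=\sum_{\gamma}\ell_0(\gamma)f(\gamma).
\end{equation}
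This sum is over the conjugacy classes of $\Gamma$ with polynomial $Q$, and
$\ell_0$ is the primitive length. The advantage of the integral is that it
is visibly unchanged when $f$ is conjugated by an element of $\ker\sn$.

Suppose now that $Q$ has distinct roots, none equal to $\pm1$, and
irreducible factors $Q_0,Q_1,\dots$ as in Lemma \ref{lem:salem}.
We recall the classification of isometries with polynomial $Q$
\cite{milnor}. The algebra $E=k[X]/Q=\prod E_j$ has the involution
$\bar X=X^{-1}$, with fixed algebra $F=\prod F_j$. For $h\in F^\times$ let
$V_h$ be $E$ with the form $\tr_{E/k}(hu\bar v)$. If $d$ is even, add a line
so that the determinant is $\Delta$. Multiplication by $X$ is an isometry
of $V_h$, and its centralizer in $\SO(V_h)$ is the torus
$T=\{u:u\bar u=1\}$. The $\Or(V)$-classes with polynomial $Q$ correspond
to those $h$, modulo norms from $E$, for which $V_h\cong V$. The same is
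true over each $k_w$.

If $d$ is even these are also the $G$-classes. If $d$ is odd each splits
into two, distinguished by the Pfaffian $\pi$ of the alternating form
$\langle(\gamma-\gamma^{-1})u,v\rangle$. It satisfies
\begin{equation}\label{eq:pf}
\pi^2=\Delta\,Q(1)\,Q(-1),
\end{equation}
and changes sign under conjugation by a reflection.

For $h\in(F\otimes k_w)^\times$, let $\kappa_j(h)=\pm1$ be the product of
the norm residue symbols of $h$ for $E_j/F_j$ at the places over $w$.
For a set $J$ of indices put $\kappa_J=\prod_{j\in J}\kappa_j$. The Hasse
invariants of $V_h$ and $V_1$ at $w$ differ by the product of all the
$\kappa_j(h)$ \cite[Section 2]{milnor}.

Give volume $1$ to the groups $K_w$ and to the maximal compact subgroup of
each $p$-adic torus. Fix $\pi$ if $d$ is odd. At a finite place define the
\emph{local factor}
\[
O^J_w(f_w)=\sum_{h:\,V_h\cong V_w}\kappa_J(h)
\int_{T(k_w)\goesinto G(k_w)}f_w(g^{-1}\gamma_hg)\,dg,
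\]
where $h$ is taken modulo norms and $\gamma_h$ has invariants $h,\pi$.
At a real place replace the integral by $1$.

\begin{lemma}\label{lem:count}
Suppose in addition that
\begin{itemize}
\item[$(*)$] for each $w\in S$, $Q$ has a factor $X^2-yX+1$ over $k_w$ that
splits over an unramified extension, and for $w=(\sqrt3)$ over $k_w$ itself.
\end{itemize}
Let $f=\prod f_w$, with $f_w$ the indicator function of $K_w$ for
$w\notin S$. Then
\[
W_Q(f)=c(E)\sum_\pi\sum_J\prod_wO^J_w(f_w),
\]
where $c(E)>0$ depends only on $K$ and the algebra with involution $E$.
The sum over $\pi$ is over the solutions of \eqref{eq:pf} in $k$, and is
omitted for even $d$. Complementary sets $J$ give equal terms.
\end{lemma}

{\bf Proof.}
The spinor norms of the rotations of a plane are the norms from the
corresponding quadratic algebra. So by $(*)$, $\sn(T(k_w))$ contains the
units for $w\in S$, and is everything for $w=(\sqrt3)$. For $w\notin S$,
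$\sn(K_w)$ contains the units. The narrow class group of $k$ has order $2$
and is generated by $(\sqrt3)$. Hence $T(\Af)G^\flat=G(\Af)$.

It follows that the integral defining $W_Q$ is the same over every coset of
$G^\flat$. It is therefore a positive constant, depending only on $K$ and
$E$, times the product of the local orbital integrals of $\gamma$.
Since $-1\in T(k)$ exchanges the sheets of the hyperboloid, conjugacy in
$G^+$ and in $G(k)$ agree for these elements. By Hasse--Minkowski we may
thus sum over $\pi$ and over all global $h$ modulo norms, imposing
$V_h\cong V$ one place at a time. By class field theory the global classes
inject into the direct sum of the local ones, with image the common kernel
of the characters $\prod_w\kappa_j$. Averaging over the group that these
characters generate gives the formula.

Replacing $J$ by its complement multiplies the factor at $w$ by the Hasse
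invariants of $V$ and $V_1$. These have product $1$ over all places.
\proofend

\subsection*{Orbital integrals of small cosets}

The last tool is a standard computation in the manner of Harish-Chandra.
Let $w$ lie over $p$, and let $T$ be a maximal torus of $G(k_w)$, with
maximal compact subgroup $T^c$. Split the Lie algebra $T$-invariantly as
$\mathfrak t\oplus\mathfrak q$, and put
$D(s)=\det(1-\mathrm{Ad}\,s^{-1}\,|\,\mathfrak q)$. An element of $T$ is
\emph{strongly regular} if its centralizer is the torus. This holds if its
polynomial has distinct roots, none equal to $\pm1$. For $d=3$ it holds as
soon as one eigenvalue is simple.

Choose lattices $\Lambda_{\mathfrak t}\subset\mathfrak t$ and
$\Lambda_{\mathfrak q}\subset\mathfrak q$ stable under $T^c$. For large $j$,
$U=\exp p^j(\Lambda_{\mathfrak t}\oplus\Lambda_{\mathfrak q})$ is a
torsion-free compact open subgroup normalized by $T^c$.
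Put $T^+=U\cap T=\exp p^j\Lambda_{\mathfrak t}$, and write $[s]$ for the
indicator function of $sU$.

\begin{lemma}\label{lem:coset}
Let $\Sigma\subset T^c$ be a compact set of strongly regular elements. For
each large $j$ there is $c>0$ such that, for all $s\in\Sigma$, every element
of $sU$ is conjugate to exactly one element $y$ of $sT^+$, and the orbital
integral of $[s]$ at any $y\in sT^+$ is $c\,|D(s)|_w^{-1}$.
\end{lemma}

{\bf Proof.}
The analytic map $(Y,Z)\mapsto\log(s^{-1}e^{-Y}se^Ze^Y)$ on
$\mathfrak q\oplus\mathfrak t$ has derivative
$(1-\mathrm{Ad}\,s^{-1})Y+Z$ at $0$. Put
$\mathcal Y=(1-\mathrm{Ad}\,s^{-1})^{-1}p^j\Lambda_{\mathfrak q}$.
By the $p$-adic inverse function theorem, for $j$ large, uniformly in $s$,
each element of $sU$ is uniquely $e^{-Y}ye^Y$ with $Y\in\mathcal Y$,
$y\in sT^+$, and all these lie in $sU$. For $j$ large the elements of $sT^+$
are strongly regular and no two are conjugate. So $g^{-1}yg\in sU$ exactly
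when $g\in T\exp\mathcal Y$. The volume of this set modulo $T$ is
proportional to that of $\mathcal Y$.
\proofend

\section{Outline}

We will build a group $K$ with two sign characters $\xi_1,\xi_2$, whose
kernels give the double covers. The discrepancy between the covers is
$W_Q(\xi_1-\xi_2)$.

Lemma \ref{lem:count} expresses $W_Q$ as a sum over sets $J$ of factors of
$Q$. At a \emph{flip place} we use the difference of two cosets that have
the same eigenvalues and are not conjugate. This cancels every term except
those in which $J$ separates two particular roots. By Lemma
\ref{lem:salem}, one of these must then be a root of unity. With one flip
place for each factor of $B$, all the holonomy is forced to be that of a twist.

In the terms that remain, the places outside $S$ contribute signed counts of
lattices, which multiply to $P(x)P'(x')$ up to a harmless factor. At the
\emph{bad places}, where roots of unity collide, we avoid counting lattices
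by using very small cosets.

This would be enough if $\xi_1-\xi_2$ could be any combination of cosets we
liked. But a group that contains the cosets we want must contain all their
products. We get rid of the unwanted products at \emph{selector places},
where each of them is conjugate to its own negative. The powers with exponent
$t$ prime to $N$ cannot be removed, and they account for the sum over $t$
in \eqref{eq:trade}. A \emph{clock place} keeps these from cancelling one another.

\section{Details}

In this section we prove Proposition \ref{prop:trade}.

Let $\mu_m$ denote the $m$th roots of unity. Fix a multiple $m$ of $12$ such
that $\mu_m$ contains every root of unity of degree at most $d+1$ over $k$.
Fix $\alpha$ with $2^\alpha\nmid m$, and put $N_0=3\cdot2^\alpha$.
Fix $z_*\in\Tw$. For a twist $z$, let $z^\dagger$ be the result of inverting
its component in $B_1$.

\subsection*{The local spaces}

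We choose the spaces $V_w$, $w\in S$, first, and $V$ afterwards.
Each $V_w$ is the orthogonal sum of a plane, the algebra $B\otimes k_w$ with
the form $\tr(u\bar v)$, and, if $d$ is even, a line that makes the
determinant $-\sqrt3$. Either the plane is hyperbolic, and we call $w$
\emph{split}, or it is the unramified quadratic extension with $p$ times
its norm form, and we call $w$ \emph{inert}. Here $p$ is the rational prime
below $w$. Let $T_{w,0}$ be the rotation group of the plane, so that it is
$k_w^\times$ or the group of elements of norm one. Let $T_w$ be the product of
$T_{w,0}$ and $\{u\in B\otimes k_w:u\bar u=1\}$. At each place we will pick an
element $\lambda_w\in T_{w,0}$ that is a square in $T_{w,0}$.

Apart from the bad places, the places of $S$ will lie over distinct primes
$p$, supplied by Dirichlet's theorem, with $p\equiv1\pmod m$ in the split
case and $p\equiv-1\pmod m$ in the inert case. Then $k_w=\Q_p$ and
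$T_w\cong T_{w,0}^{n+1}$. We number the coordinates $0,\dots,n$, with
coordinate $1$ belonging to $B_1$. At these places we take $U_w$ from
Lemma \ref{lem:coset}, with $\Sigma$ the strongly regular elements of finite
order. For these $|D(s)|_w=1$. We arrange that $T_w^+$ is the product of
$n+1$ copies of a group $T^+_{w,0}$, and that $U_w$ is trivial modulo $p$ on a
$T_w^c$-stable lattice. Then the eigenvalues of an element of $sU_w$ are
congruent to those of $s$, for every $s\in T_w^c$.

\medskip
{\bf Bad places.}
These are all the places dividing $m$. They are split, and
$\lambda_w=(1+m)^2$. Let $\Sigma$ consist of the strongly regular elements
$(\lambda_w^t,\zeta)$, with $t\in\hat\Z^\times$ and $\zeta\in B$ of finite
order. This set is compact, because $\lambda_w^t$ is never a root of unity.
Take $U_w$ from Lemma \ref{lem:coset}, with $T_w^+$ a product of a subgroup
$T^+_{w,0}$ of $T_{w,0}$ and one subgroup for each $B_j$. Take it so small that
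its elements have no eigenvalue in $\mu_m$ other than $1$, and that
\begin{equation}\label{eq:small}
|\lambda-\zeta|_w=|\lambda_w^t-\zeta|_w\qquad
(t\in\hat\Z^\times,\ \lambda\in\lambda_w^tT^+_{w,0},\ \zeta\in\mu_m).
\end{equation}

At $w=(\sqrt3)$ we keep in reserve a second space, with the form on $B_1$
multiplied by $\sqrt3$. As $B_1$ is an unramified field extension there, this
has the same determinant and the opposite Hasse invariant. We choose $U_w$
for both spaces, with the same $T_w^+$.

For $z\in\Tw$ define the positive rational number
\[
C_z=\prod_{w\ \mathrm{bad}}
\frac{|P_z(\lambda_w+\lambda_w^{-1})|_w}{|D(\lambda_w,z)|_w}.
\]
For any $p$-adic unit $y$ and $t\in\hat\Z^\times$ we have $|y^t-1|=|y-1|$.
So $C_z$ is unchanged if each $(\lambda_w,z)$ is replaced by its $t$th power.
Choose nonzero integers $\nu_z$ proportional to $b_z/C_z$.

\medskip
{\bf Flip places.}
For each factor $B_j$ take one inert place with
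$p\equiv-1\pmod{2^{\alpha+1}m}$. Choose a coordinate $e$ belonging to $B_j$,
and let $\sw:T_w\to T_w$ exchange coordinates $0$ and $e$. Let $\lambda_w$ be
the $e$th coordinate of $z_*$ times an element $\delta$ of order $2^\alpha$.
No odd power of $\lambda_w$ lies in $\mu_m$.

\medskip
{\bf The clock place.}
Let $N$ be a multiple of $m^2N_0$ such that $\lambda_w^N\in T^+_{w,0}$ at each
bad place. Take one split place with $p\equiv1\pmod{2N}$, and let $\lambda_w$
have order $N$.

\medskip
Call the places chosen so far \emph{working places}. We now list the cosets
we want. For $z\in\Tw$, form a tuple $(s_w)$ indexed by the working places as
follows. Take $s_w$ to be $(\lambda_w,z)$ or $(\lambda_w,z^\dagger)$, and then at
each flip place either apply $\sw$ or do not. Give this tuple the sign of
$\nu_z$, reversed once for each use of $\sw$. Let $I$ index the tuples
obtained from all $z$ and all these choices, each repeated $|\nu_z|$ times.
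Write $\phi_w(i)$ for the entries and $\epsilon_i$ for the sign of tuple $i$.
Since the twists have the same twelfth power, and by the choice of $\lambda_w$
at the flip places,
\begin{equation}\label{eq:ratio}
\phi_w(i)^{N_0}=\phi_w(j)^{N_0}\qquad(i,j\in I,\ w\mbox{ working}).
\end{equation}
At working places put $H_w=1$.

\medskip
{\bf Selector places.}
We take one for each pair $(\psi,u)$ of the following two kinds, where
$\psi=(\psi_0,\psi_1)$ is a map from $I$ to $\{(\pm1,0),(0,\pm1)\}$.
\begin{itemize}
\item[(I)] $\psi$ is arbitrary, and $u\in\{3\}\cup\{2,4,\dots,2^{\alpha-1}\}$.
\item[(II)] $\psi$ is constantly $(1,0)$, and $u$ is an odd prime dividing $N$.
\end{itemize}
The place is split, $p\equiv1\pmod{8um}$, and $\lambda_w$ has order $4um$. Put
\[
\phi_w(i)=(\lambda_w^{\psi_0(i)},\lambda_w^{\psi_1(i)},1,\dots,1),\qquad
H_w=\mu_{2m}^{n+1},\qquad \xi_w(\eta)=\prod_{j=0}^n\eta_j^m\quad(\eta\in H_w).
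\]
Here we take $U_w$ to be a principal congruence subgroup for the obvious
unimodular lattice. The Weyl group permutes and inverts the coordinates, with
an even number of inversions if $d$ is odd. Its elements have
representatives that preserve the lattice, and so normalize $U_w$. After
multiplication by elements of $T_w^c$ they have trivial spinor norm.

\medskip
{\bf The extra place.}
If $d=3$, and only then, take one more inert place, with
$p\equiv-1\pmod{4m}$ and $\lambda_w$ of order $2m$. Put
\[
\phi_w(i)=(\lambda_w,1),\qquad
H_w=\{\eta\in\mu_{2m}^2:\eta_0^m=\eta_1^m\},\qquad\xi_w(\eta)=\eta_0^m.
\]

\subsection*{The global space}

This completes $S$. For $\lambda\in T_{w,0}$ let $\one_w(x,\lambda)$ be $1$ if
$x=y+y^{-1}$ for some $y\in\lambda T^+_{w,0}$, and $0$ otherwise.
By strong approximation there is $x_1\in\OO$ with $|x_1|>2>|x_1'|$ that is as
close as we like to $\lambda_w^{1/2}+\lambda_w^{-1/2}$ at each $w\in S$. So we
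can arrange that $x_0=x_1^2-2$ satisfies
\begin{equation}\label{eq:x0}
x_0>2>|x_0'|,\qquad\one_w(x_0,\lambda_w)=1\quad(w\in S).
\end{equation}

Put $\Delta=-\sqrt3$ if $d$ is even, and
$\Delta=(4-x_0^2)Q_{z_*}(1)Q_{z_*}(-1)$ if $d$ is odd. Then $\Delta<0<\Delta'$.
Each $V_w$ has determinant $\Delta$ modulo squares. For odd $d$ this follows
from \eqref{eq:pf}, because by \eqref{eq:x0} $V_w$ has an isometry with
polynomial $(X^2-x_0X+1)Q_{z_*}$.

At all other places, including the real ones, put
$V_w=\langle1,\dots,1,\Delta\rangle$. For one of our two choices at
$(\sqrt3)$ the Hasse invariants have product $1$. For that choice the $V_w$
are the completions of a space $V$ over $k$ \cite[72:1]{omeara}.
Choose $L$ and $K_w$ as in Section \ref{sec:arith}.

\subsection*{The manifolds}

Extend $\phi_w$ and $\psi$ to homomorphisms on $\Z^I$, regarding each $i\in I$
as a basis vector. For $a\in\Z^I$ put $t(a)=\sum a_i$ and
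$\epsilon(a)=\prod\epsilon_i^{a_i}$. Let
\[
\Omega=\{a\in N_0\Z^I:\ t(a)\equiv0\pmod N\}.
\]
Let $K_S$ be the union of the cosets $\prod_{w\in S}\phi_w(a)\eta_wU_w$, over
$a\in\Z^I$ and $\eta_w\in H_w$. It is a compact open subgroup.
On such a coset put
\[
\xi_1=\epsilon(a)\prod_w\xi_w(\eta_w),\qquad\xi_2=(-1)^{t(a)}\xi_1.
\]

\begin{lemma}\label{lem:group}
If $a\in\Omega$ then $\phi_w(a)\in(\ker\xi_w)U_w$ for all $w\in S$.
The functions $\xi_1,\xi_2$ are well-defined characters of $K$. The group
$\Gamma=G^+\cap K$ is torsion-free, and both characters are nontrivial on it.
\end{lemma}

{\bf Proof.}
Let $a\in\Omega$. At a working place, \eqref{eq:ratio} gives
$\phi_w(a)=\phi_w(i)^{t(a)}\in U_w$. At a selector of kind (I), $2u$ divides
$N_0$, and so divides $\psi_0(a)$ and $\psi_1(a)$. Thus $\phi_w(a)\in H_w$.
Moreover $\psi_0(a)+\psi_1(a)$ is $t(a)$ minus twice a sum of entries of $a$,
so it is divisible by $2N_0$, hence by $4u$. Thus $\xi_w(\phi_w(a))=1$.
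At the remaining places $\phi_w(a)=1$ or lies in $\mu_m^{n+1}\subset\ker\xi_w$,
since $t(a)$ is divisible by $4u$ for kind (II), and is even.

Conversely, suppose $\phi_w(a)\in H_wU_w$ for all $w$. At a selector this says
$2u\mid\psi_0(a)$. Using kind (I) with $\psi_0(a)=a_i$ we get $a\in N_0\Z^I$.
The clock gives $N\mid t(a)$. So $a\in\Omega$. Since $\epsilon$ and $(-1)^t$ are
trivial on $\Omega$, the characters are well defined.

Let $\gamma\in\Gamma$ have finite order, and lie in a coset belonging to $a$.
Then $\gamma^m=1$. At a selector this gives $(\phi_w(a)\eta_w)^m=1$, so
$\phi_w(a)\in H_w$, and as before $a\in N_0\Z^I$. The clock gives
$N\mid m\,t(a)$, so $mN_0\mid t(a)$. At a flip place, then,
$\phi_w(a)=\phi_w(i)^{t(a)}=1$. So $\gamma\in U_w$, and $\gamma=1$.

Finally, take a selector place and $\eta$ of order $2m$. The element
$(\eta,1,\dots,1)$ at that place lies in $K$, and both characters are $-1$ on it.
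It is a square in $T_w$, so it lies in $\ker\sn$, and hence in the closure
of $\Gamma$.
\proofend

Let $M_1,M_2$ be the connected double covers of $\Gamma\goesinto H^d$ defined by
$\xi_1,\xi_2$. For $w\in S$ and $s\in T_w^c$ put
\[
\Phi_w(s)=\sum_{\eta\in H_w}\xi_w(\eta)\,[s\eta].
\]
Let $f_a$ be the product of the functions $\Phi_w(\phi_w(a))$ for $w\in S$ and
the indicator functions of the $K_w$ for $w\notin S$. The permutation
character of the cover $M_j$ is $1+\xi_j$. So if $Q$ is the polynomial of the
type $(x,P)$, then \eqref{eq:unfold} and Lemma \ref{lem:group} give
\begin{equation}\label{eq:diff}
W_{M_1}(x,P)-W_{M_2}(x,P)=W_Q(\xi_1-\xi_2)
=2\sum_{a\in\Z^I/\Omega,\ t(a)\ \mathrm{odd}}W_Q(f_a).
\end{equation}

\subsection*{Cancellation}

\begin{lemma}\label{lem:flip}
Let $Q$ be as in Lemma \ref{lem:count}. Let $w\in S$ be inert, and let $\sw$
exchange coordinates $0$ and $e$. Let $\mathcal S\subset T_w$ be a set of
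strongly regular elements of finite order, closed under inverting
coordinate $1$. Then
\[
O_w^J\Bigl(\sum_{s\in\mathcal S}([s]-[\sw\,s])\Bigr)
=c\sum_y\bigl(\beta(y_0)-\beta(y_e)\bigr),
\]
where $c>0$ depends only on $w$. Here $y$ runs over the elements of
$\mathcal ST_w^+$ with polynomial $Q$, and $\beta$ is $-1$ on the roots of the
$Q_j$ with $j\in J$, and $+1$ on the other roots of $Q$.
\end{lemma}

{\bf Proof.}
The form on the plane with coordinate $0$ is $p$ times a unimodular one, and
the other planes are unimodular. So the invariant $h$ of $y$ has odd valuation
at the place belonging to the root $y_0$, and even valuation at the others.
The quadratic extensions involved are unramified, so $\kappa_J(h)=\beta(y_0)$.
Likewise $\sw\,y$ has sign $\beta(y_e)$. Now apply Lemma \ref{lem:coset}.
If $d$ is odd, exactly half of the elements have Pfaffian $\pi$, in both sums.
This is because inverting a coordinate is conjugation by a reflection, which
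preserves $h$ and reverses the Pfaffian.
\proofend

\begin{lemma}\label{lem:select}
Suppose $t=t(a)$ is odd and $W_Q(f_a)\ne0$. Then $t$ is prime to $N$, and
$a\equiv t\,i\pmod\Omega$ for a unique $i\in I$.
\end{lemma}

{\bf Proof.}
We claim that for each selector $(\psi,u)$,
\begin{equation}\label{eq:claim}
\psi_0(a)\mbox{ is not an odd multiple of }u.
\end{equation}
Suppose it is. Then $s=\phi_w(a)$ has $s_0^{2m}=-1$. Inverting coordinate $0$
multiplies $s$ by $(s_0^{-2},1,\dots,1)$, which is an element of $H_w$ with
$\xi_w=-1$. Inverting a coordinate of $s$ that lies in $\mu_{2m}$ multiplies $s$
by an element of $\ker\xi_w$. The Weyl group preserves $H_w$ and $\xi_w$.
So if $d$ is even, or if some coordinate of $s$ lies in $\mu_{2m}$, there is a
Weyl element taking $\Phi_w(s)$ to $-\Phi_w(s)$. It has a representative in
$\ker\sn$, and so $W_Q(f_a)=0$, a contradiction.

For $d\ge5$ we have $s_2=1$, and for kind (II) we have $s_1=1$. So the claim is
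proved except for kind (I) in dimension $3$. Kind (II) already shows that $t$
is prime to $N$.

Let $d=3$. If $Q$ is reducible, it has a root in $\mu_m$ by Lemma
\ref{lem:salem}. Some element of $sH_wU_w$ has polynomial $Q$, and reducing
modulo $p$ shows that a coordinate of $s$ lies in $\mu_{2m}$. So the argument
above applies.

We show that $Q$ cannot be irreducible. All the cosets that make up $f_a$ have
representatives in our sets $\Sigma$:
\begin{itemize}
\item At bad places and the clock they are $(\lambda_w^t,\zeta)$ with
$\zeta\in\mu_{12}$, and we may replace $t$ by an element of $\hat\Z^\times$
congruent to it modulo $N$.
\item At the flip place they lie in $(\delta^c,\delta^{c'})\mu_{12}^2$, and at
selectors in $(\lambda_w^c,\lambda_w^{c'})H_w$, in both cases with $c\pm c'$ odd.
The coordinate with odd exponent is a simple eigenvalue.
\item At the extra place $\Phi_w(\phi_w(a))$ is the function of Lemma
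\ref{lem:flip}, with $e=1$ and $\mathcal S=\{s:s_0^m=-1,\ s_1^m=1\}$.
\end{itemize}
By Lemma \ref{lem:coset}, $Q$ is the polynomial of an element of $T_w$ for each
$w\in S$. If $Q$ were irreducible, Lemma \ref{lem:count} would therefore apply.
But $\beta$ would be constant for every $J$, so the factor at the extra place
would vanish. This proves \eqref{eq:claim} in all cases.

For kind (I), $\psi_0(a)$ can be any combination of the $a_i$ with coefficients
$0,\pm1$. Some $a_i$ is odd. If another entry $a_j$ were odd, one of
$a_i\pm a_j$ would be an odd multiple of $2$. So every other $a_j$ is even.
Taking $u=2,4,\dots,2^{\alpha-1}$ shows that $2^\alpha\mid a_j$. Taking $u=3$ shows
that none of the odd numbers $a_i$, $a_i+a_j$, $a_i-a_j$ is divisible by $3$, so
$3\mid a_j$. Hence $a-t\,i\in\Omega$.
\proofend

At a selector place, $\phi_w(i)$ is a Weyl conjugate of $(\lambda_w,1,\dots,1)$,
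so we may replace it by that element without changing $W_Q(f_{ti})$.
Collecting the tuples that belong to each $z$ turns \eqref{eq:diff} into
\begin{equation}\label{eq:collected}
W_{M_1}(x,P)-W_{M_2}(x,P)=
2\sum_{t\in(\Z/N)^\times}\ \sum_{z\in\Tw}\nu_z\,W_Q(f_{z,t}).
\end{equation}
Here we lift $t$ to $\hat\Z^\times$, and $f_{z,t}$ is a product of local
functions. With
$\mathcal S_w=\{(\lambda_w,z)^t,(\lambda_w,z^\dagger)^t\}$, its factors in $S$ are
\[
\begin{array}{ll}
\sum_{s\in\mathcal S_w}[s]&\mbox{at bad places and the clock,}\\[3pt]
\sum_{s\in\mathcal S_w}([s]-[\sw\,s])&\mbox{at flip places,}\\[3pt]
\Phi_w(\lambda_w^t,1,\dots,1)&\mbox{at selectors and the extra place.}
\end{array}
\]

Suppose $Q$ is the polynomial of an element in the support of $f_{z,t}$.
The clock shows that its roots are distinct and different from $\pm1$.
Condition $(*)$ holds at bad places by Lemma \ref{lem:coset}. At the other
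places of $S$ it holds by Hensel's lemma, since each coset has a coordinate
that is a simple eigenvalue modulo $p$. So we may use Lemma \ref{lem:count}.

\begin{lemma}\label{lem:isolate}
If $W_Q(f_{z,t})\ne0$ then $Q=(X^2-xX+1)Q_{z^t}$, with $x\in\OO$ and $x>2>|x'|$.
For such $Q$, only $J=\{0\}$ and its complement contribute in Lemma
\ref{lem:count}.
\end{lemma}

{\bf Proof.}
Take a nonzero term, and consider the flip place belonging to $B_j$. By Lemma
\ref{lem:flip}, $Q$ has roots $y_0$ and $y_e$ in different irreducible factors,
exactly one of them indexed by $J$. Here $y_0$ is congruent to $\lambda_w^t$, and
$y_e$ to an eigenvalue $\zeta$ of $z^t$ on $B_j$. By Lemma \ref{lem:salem} one of
$y_0,y_e$ lies in $\mu_m$. Roots of unity of order prime to $p$ stay distinct
modulo $p$, and $\lambda_w^t\notin\mu_m$. So $y_0$ is a root of $Q_0$, and
$y_e=\zeta$.

Thus for each $j$ the characteristic polynomial of $z^t$ on $B_j$, which is
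irreducible, divides $Q$, and $J$ separates it from $Q_0$. These polynomials
are distinct and have total degree $2n$.
\proofend

\subsection*{The surviving terms}

From now on $x\in\OO$, $x>2>|x'|$, and $J=\{0\}$. If $Q=(X^2-xX+1)Q_z$ for a
twist $z$, we identify $E$ with $E_0\times B$ by sending $X$ to $z$ in the second
factor. Then $E$, the spaces $V_h$ and the constant $c(E)$ do not depend on $z$.
Nor does the square class of
\[
Q_z(1)Q_z(-1)=(-1)^nP_z(2)P_z(-2),
\]
which as in \eqref{eq:pf} is the determinant of the form $\tr(u\bar v)$ on $B$.
So for odd $d$ the solvability of \eqref{eq:pf} depends only on $x$. It is
solvable for $x=x_0$. When it is not solvable we put $A_t(x)=0$, and we now
assume that it is.

\begin{lemma}\label{lem:ordinary}
Let $w\notin S$ be finite, let $z$ be any twist in $B$, and let
$Q=(X^2-xX+1)Q_z$. The local factor at $w$ is
\[
a_w(x)\ \bigl(P_z(x)P_z(-2),\,x^2-4\bigr)_w\ |P_z(x)|_w^{-1},
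\]
where $(\ ,\ )_w$ is the Hilbert symbol and $a_w(x)$ does not depend on $z$.
If $x^2-4$ is a unit at $w$ then $a_w(x)=1$. In all cases $a_w(x_0)\ne0$.
\end{lemma}

{\bf Proof.}
Write $T(k_w)=T^c\times\Lambda$ with $\Lambda$ free abelian, and let $\gamma$ be
multiplication by $X$. The lattices in $V_w$ isometric to $L_w$ form one orbit
of $G(k_w)$, since $L_w$ admits a reflection. So the local factor is
\[
\sum_h\kappa_0(h)\cdot\#\bigl(\{\gamma\mbox{-stable lattices in }V_h
\mbox{ isometric to }L_w\}/\Lambda\bigr),
\]
where $h$ may now run over all classes. Since $w\nmid m$, the roots of $Q_z$ stay
distinct from one another and from $\pm1$ modulo $w$, and $\OO_w[z]$ is the
maximal order of $B\otimes k_w$. Let $\varpi$ be a uniformizer and $q$ the size
of the residue field.

\smallskip
\emph{Case 1: $x^2-4$ is a unit.}
Then $L_w$ is unimodular, and we are counting unimodular lattices. Let $j$ be
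the valuation of $P_z(x)$. We must show that the signed count is $q^j$ if $E_0$
splits at $w$, and $(-q)^j$ if it does not.

A $\gamma$-stable lattice is an orthogonal sum of pieces, one for each minimal
set of eigenvalues modulo $w$ that is closed under Frobenius and inversion.
On a piece where the eigenvalues are simple modulo $w$, $\gamma$ generates an
unramified maximal order. There only the class of units $h$ admits a
unimodular lattice, and it admits one modulo $\Lambda$. This settles $j=0$.

If $j>0$ there is exactly one other piece. It has the form
$(E_0\otimes k_w)^2$, and $\gamma$ acts on it as $(\lambda,\zeta)$, where
$\zeta\in\mu_m$ and $\lambda-\zeta$ is $\varpi^j$ times a unit. The scalar $\zeta$ is
a limit of powers of $\gamma$, so our lattices are modules over
$R=\OO_w[\zeta]$, the maximal order of $E_0\otimes k_w$.

If $E_0$ splits, they correspond to the lattices in $k_w^2$ stable under a
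diagonal matrix whose entries differ by $\varpi^j$ times a unit. Modulo
$\Lambda$ these are spanned by $(1,0)$ and $(c,1)$, with
$c\in\varpi^{-j}\OO_w/\OO_w$. The count is $q^j$.

If $E_0$ does not split, a unimodular lattice meets the two eigenlines in
ideals $\mathfrak a_0,\mathfrak a_1$. It is obtained by glueing these along an
anti-isometry
$\mathfrak a_0^*/\mathfrak a_0\to\mathfrak a_1^*/\mathfrak a_1$ of modules
isomorphic to $R/\varpi^g$, for some $g\ge0$. Both components of $h$ must have
valuation congruent to $g$ modulo $2$, and then the ideals are determined.
So $\kappa_0(h)=(-1)^g$. For $g>0$ the glueing is given by a unit of
$R/\varpi^g$ with prescribed norm, and there are $(q+1)q^{g-1}$ of these.
The lattice is $\gamma$-stable exactly when $g\le j$. The signed count is
\[
1+\sum_{g=1}^j(-1)^g(q+1)q^{g-1}=(-q)^j.
\]

\smallskip
\emph{Case 2: $x\equiv\pm2$ modulo $w$.}
Now the ring $\OO_w[\gamma]$ is the product of the maximal order of
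$B\otimes k_w$ and a ring depending only on $x$. So the count does not depend
on $z$. Also $P_z(x)\equiv P_z(\pm2)$ is a unit, and the square class of
$P_z(x)P_z(-2)$ is that of $P_z(2)P_z(-2)$ or of $1$, according to the sign.
This does not depend on $z$ either, so the formula holds for some $a_w(x)$.

It remains to see that $a_w(x_0)\ne0$. A stable lattice is an orthogonal sum
$L_0\oplus L_B$ with $L_B\subset B\otimes k_w$. The determinant of $L_B$ has even
valuation, so $L_B$ is unimodular. This fixes the class of $h$ on $B$, and the
Hasse invariant of $V_w$ then fixes its remaining component. So there is no
cancellation, and we need only one lattice.

The unimodular lattice $L_B$ has rank $2n<d$, so it is an orthogonal summand of
$L_w$. Call its complement $L_0$. We must find an isometry of $L_0$ with
polynomial $X^2-x_0X+1$. If $d$ is odd, $L_0$ is binary, and its determinant has
valuation at most $1$ and the square class of $4-x_0^2$. So it is similar to the
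norm form on the maximal order of $E_0\otimes k_w$, and we multiply by $X$.
If $d$ is even, $L_0$ is unimodular and ternary, so it is similar to the
determinant form on integral $2\times2$ matrices of trace zero. Recalling that
$x_0=x_1^2-2$, we conjugate by
$\left(\begin{smallmatrix}x_1&-1\\1&0\end{smallmatrix}\right)$.
\proofend

{\bf Completion of the proof of Proposition \ref{prop:trade}.}
Let $Q=(X^2-xX+1)Q_{z^t}$ and $P=P_{z^t}$. At each real place exactly one class
$h$ gives the right signature, and the local factor is $1$. We claim that the
local factors of $f_{z,t}$ in $S$ are as follows, with nonzero constants $c_w$
that do not depend on $x$, $z$, $t$ or $\pi$:
\[
\begin{array}{ll}
c_w\,|D(\lambda_w,z)|_w^{-1}\,\one_w(x,\lambda_w^t)&\mbox{at bad places,}\\[3pt]
c_w\,\one_w(x,\lambda_w^t)&\mbox{at the clock and flip places,}\\[3pt]
c_w\sum_{\eta\in\mu_{2m}}\eta^m\,\one_w(x,\lambda_w^t\eta)&\mbox{at selectors,}\\[3pt]
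c_w\sum_{\eta^m=-1}\one_w(x,\eta)&\mbox{at the extra place.}
\end{array}
\]

At a working place, an element of $(\lambda_w,z)^tT_w^+$ with polynomial $Q$ must
be $(\lambda,z^t)$ with $\lambda+\lambda^{-1}=x$, because of the smallness of
$T_w^+$. The same holds for $z^\dagger$, with the opposite Pfaffian. At split
places $\kappa_0=1$, and we apply Lemma \ref{lem:coset}. At flip places and the
extra place we apply Lemma \ref{lem:flip}, where every term
$\beta(y_0)-\beta(y_e)$ is $-2$.

At a selector, $\lambda_w^t\notin\mu_{2m}$. So the coset of
$(\lambda_w^t\eta_0,\eta_1,\dots,\eta_n)$ can contain an element with polynomial
$Q$ only if $\eta_1^{\pm1},\dots,\eta_n^{\pm1}$ are the roots of $Q_{z^t}$.
There are $2^nn!$ such arrangements. All are strongly regular and have
$\xi_w=\eta_0^m$, and for odd $d$ half of them give each Pfaffian.
Lemma \ref{lem:coset} now proves the claim.

If one of the factors in $S$ vanishes, it does so for all $z$, and we put
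$A_t(x)=0$. Suppose none does. At split places $x^2-4$ is then a square. At all
places of $S$ other than the bad ones, $x^2-4$, $P(x)$ and $P(-2)$ are units.
So the symbol $(P(x)P(-2),x^2-4)_w$ is $1$ throughout $S$. It is $1$ at the first
real place, and at the second it is the sign of $(-1)^nP'(x')$. By Hilbert
reciprocity and the product formula,
\[
\prod_{w\notin S,\ \mathrm{finite}}
\bigl(P(x)P(-2),x^2-4\bigr)_w\,|P(x)|_w^{-1}
=(-1)^nP(x)P'(x')\prod_{w\ \mathrm{bad}}|P(x)|_w .
\]
By \eqref{eq:small}, the last product and the factors
$|D(\lambda_w,z)|_w^{-1}$ together make $C_z$. Everything else in Lemma
\ref{lem:count} is independent of $z$. Hence
\[
W_Q(f_{z,t})=\tilde A_t(x)\,C_z\,P(x)P'(x'),
\]
with $\tilde A_t(x)$ independent of $z$. As $\nu_zC_z$ is proportional to $b_z$,
\eqref{eq:collected} and Lemma \ref{lem:isolate} give \eqref{eq:trade}, with $A_t$
a fixed nonzero multiple of $\tilde A_t$. They also give the vanishing for all
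other types.

The local factors are even in $t$, so $A_t=A_{-t}$. Finally take $x=x_0$.
By \eqref{eq:x0}, the factor at the clock vanishes unless $t=\pm1$.
Let $t=1$. At a selector, the term for $\eta$ is nonzero only if
$\lambda_w\eta=\lambda_w^{\pm1}$. Since $u>1$ we have $\lambda_w^2\notin\mu_{2m}$, so
only $\eta=1$ occurs and the factor is $c_w$. The other factors are nonzero by
\eqref{eq:x0} and Lemma \ref{lem:ordinary}. So $A_1(x_0)\ne0$.
\proofend

{\bf Note.}
The number of selector places is exponential in the size of $I$, so these
manifolds are enormous. We have not tried to economize.

\section{Implications}

Let $M_1,M_2$ come from Proposition \ref{prop:trade}. They have the same volume.
By Proposition \ref{prop:heat}, the difference of their heat traces is
governed by the numbers
\[
\sum_P\bigl(W_{M_1}-W_{M_2}\bigr)(x,P)\,\frac{\chi_\sigma(P)}{P(x)}
=\sum_tA_t(x)\sum_zb_z\,\chi_\sigma(P_{z^t})\,P'_{z^t}(x').
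\]
Put
\[
R_\sigma(Y)=\sum_zb_z\,\chi_\sigma(P_z)\,P_z'(Y).
\]
The automorphism that raises roots of unity to the power $t$ takes $P_z$ to
$P_{z^t}$. So the inner sum is $R_\sigma(x')$ if $t\equiv\pm1\pmod{12}$, and
$R'_\sigma(x')$ otherwise. If $R_\sigma=0$, then $\sigma$ contributes equally to
the two manifolds. In any case, the number belonging to $x_0$ is
$2A_1(x_0)R_\sigma(x_0')$.

\medskip
{\bf Proof of Theorem \ref{th:main}.}
Write $n$ as $n_0\in\{1,2\}$ plus a sum of distinct powers $2^j$ with $j\ge1$.
A root of unity of order $2^{j+2}$ has degree $2^{j+1}$ over $k$. Let $B$ be the
product of $n_0$ copies of $k(\sqrt{-1})=\Q(\mu_{12})$ and the fields generated
by these roots of unity. Each polynomial of degree $n_0$ in the tables of
Section \ref{sec:ex} comes from $n_0$ elements of $\mu_{12}$. Appending the fixed
roots of unity of $2$-power order makes them into a twist $z$. Then $P_z$ is
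the polynomial from the table times a fixed $P_0\in\Z[Y]$. Take $b_z$ from the
table, and apply Proposition \ref{prop:trade}.

By \eqref{eq:rel}, $\sum b_zP_z(Y_1)P_z'(Y_2)=0$. So $R_\sigma=0$ whenever
$\chi_\sigma$ is linear in $P$. An exterior power of $\R^d$ restricts to a sum of
exterior powers of $\R^{d-1}$, and this proves (1).

The same identity shows that \eqref{eq:trade} sums to zero over $P$. Now
$\sum_PW_M(x,P)=\sum_{j\ge1}(\ell/j)\,\pi_M(\ell/j)$, where $\pi_M$ counts
oriented primitive geodesics by length. Induction on the length gives (2).

The symmetric square of $\R^d$ restricts to a sum of trivial and standard
representations and one copy of $\sigma$, the trace-free symmetric square of
$\R^{d-1}$. Its character is the square of the trace, up to characters of
exterior powers. So by \eqref{eq:rel} and \eqref{eq:notrel}, $R_\sigma$ is
$12YP_0$ or $12(Y^2-2)P_0$. This is a rational polynomial with all its roots
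in $(-2,2)$. It does not vanish at $x_0$, and so does not vanish at $x_0'$.
The difference of the heat traces is therefore a positive function of $\tau$
times a series $\sum_\ell c_\ell e^{-\ell^2/4\tau}$ with some $c_\ell\ne0$.
As $\tau\to0$ the first nonzero term dominates. This proves (3).
\proofend

{\bf Proof of Theorem \ref{th:many}.}
Put $g=\lfloor\sqrt d\rfloor-2$, which is positive by the hypothesis.
Write $\zeta_j$ for a root of unity of order $j$. Consider the $2^g$ twists
\[
z=(\zeta_3,\ \pm\zeta_5,\ \pm\zeta_7,\ \dots,\ \pm\zeta_{2g+3},\ \dots).
\]
The components shown contribute at most $1+g(g+3)/2\le(d-2)/2\le n$ to the
degree of $P_z$. We make up the rest, by binary expansion, with fixed roots of
unity of distinct orders among $4,8,16,\dots$. No order here is divisible by
$12$, so the cyclotomic polynomials stay irreducible over $k$. Thus the $P_z$
are distinct polynomials in $\Z[Y]$.

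Each condition $R_\sigma=0$ amounts to $n+1\le d$ homogeneous linear equations
over $\Q$ in the $b_z$. For all the $\sigma$ in $\rho$ together there are fewer
than $2^g$ equations, so there is a nonzero integer solution. Discard the
twists with $b_z=0$ and apply Proposition \ref{prop:trade}. The manifolds are
isospectral on every subrepresentation of $\rho$. But $W_{M_1}-W_{M_2}$ takes
the nonzero value $2A_1(x_0)b_zP_z(x_0)P_z(x_0')$ at $(x_0,P_z)$. By Proposition
\ref{prop:char} they are not representation-equivalent.

The irreducible representations of $\Or(d-1)$ that occur in tensors of rank at
most $j$ are indexed by partitions of integers up to $j$. There are at most
$(j+1)e^{\pi\sqrt{2j/3}}$ of these, and the forms add at most $d$ more.
As $\pi/\sqrt{21}<\log2$, we may take $j=\lfloor d/14\rfloor$ when $d$ is large.
\proofend

\section{Flat counterexamples}

The disconnected example of Doyle and Rossetti \cite[Section 8]{dr} comes from
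a relation among the rotations of a hexagonal torus. We use the same relation,
and get a connected manifold by coupling the rotations to translations of a
second torus.

\medskip
{\bf Proof of Theorem \ref{th:flat}.}
In $H=(\Z/6)^2$ consider two sets, each made of six elements of order $6$:
\[
R_1=\pm\{(3,1),(3,2),(1,0)\},\qquad R_2=\pm\{(2,1),(2,3),(2,5)\}.
\]
Let $R$ be either one. Define $g:H\to\Z$ to be $6$ at $0$, $1$ on $R$, and $0$
elsewhere. For each homomorphism $l:H\to\Z/6$, the number
$n_l=\sum_hg(h)\cos(2\pi l(h)/6)$ is a nonnegative integer. By Fourier inversion,
\begin{equation}\label{eq:code}
\sum_ln_l\cos(2\pi l(h)/6)=36\,g(h).
\end{equation}
In particular $\sum n_l=216$. Listing each $l$ exactly $n_l$ times gives a
homomorphism $c:H\to(\Z/6)^{216}$. It is injective, since $g(h)<g(0)$ for
$h\ne0$. Pad it with zeros to length $d-2$.

Let $h=(h_1,h_2)$ act on the product of a hexagonal torus and $(\R/6\Z)^{d-2}$,
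rotating the first factor through $2\pi h_1/6$ and translating the second by
$c(h)$. The action is free, so the two choices of $R$ give two flat manifolds.

On the natural bundle belonging to $\rho$, the heat trace of the quotient is
\[
\frac1{36}\sum_{h\in H}\chi_\rho(y_h)\,\vartheta(h_1)\,\Theta(c(h)).
\]
Here $y_h=2\cos(2\pi h_1/6)$, and $\chi_\rho(y_h)$ is the character of the
rotation. The functions $\vartheta$ and $\Theta$ are the equivariant heat traces
on functions on the two factors. If $h_1\ne0$ then $\vartheta(h_1)=1$, since
the rotation fixes only the trivial character of the torus. And $\Theta(c)$ is
proportional to $\sum_{v\equiv c}e^{-|v|^2/4\tau}$, so it depends only on how many
entries of $c$ are $0$, $\pm1$, $\pm2$ and $3$.

Applying \eqref{eq:code} to $0,h,2h,3h$ determines these counts. If $h$ does not
have order $6$ they do not depend on $R$. If $h$ has order $6$, then before
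padding they are $(48,84,60,24)$ for $h\in R$ and $(36,72,72,36)$ for $h\notin R$.
The shortest vectors $v$ have squared lengths $540$ and $684$, so the two
resulting functions $\Theta_{\rm in}$ and $\Theta_{\rm out}$ are different.
The heat traces of our two manifolds differ by
\[
\frac1{18}\,(\Theta_{\rm in}-\Theta_{\rm out})\,
\bigl(2\chi_\rho(-2)+\chi_\rho(1)-3\chi_\rho(-1)\bigr).
\]
For forms, $\chi_\rho(y)$ has degree at most $1$ in $y$, and the last factor is
$0$. For symmetric $2$-tensors it is monic of degree $2$, and the last factor
is $6$.
\proofend

\section{Fixed dimension}

Theorem \ref{th:many} shows that a list of bundles that determines the
representation for all hyperbolic $d$-manifolds must grow with $d$.
It leaves open whether, for each fixed $d$, some finite list will do.
In dimension $3$, for instance, we do not know whether the spectra on
functions, $1$-forms and symmetric $2$-tensors together are enough.

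Our construction cannot settle this as it stands, because over $\Q(\sqrt3)$
there are only finitely many twists in each dimension. A larger field offers
more twists. But each new real place adds a factor to the norm $P(x)P'(x')$,
and so multiplies the number of equations that the $b_z$ must satisfy.

\end{document}
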